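\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathsf A}\newcommand{\sP}{\mathsf P}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}\newcommand{\Cx}{\mathbb C^\times}
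\newcommand{\tG}{\widetilde G}\newcommand{\one}{\mathbf 1}\newcommand{\rev}{\mathrm{rev}}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\SV}{SVec}\DeclareMathOperator{\Vc}{Vec}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\FPdim}{FPdim}\DeclareMathOperator{\CY}{CY}
\DeclareMathOperator{\Sk}{Sk}\DeclareMathOperator{\Sq}{Sq}\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\Aut}{Aut}

\title{Four-Manifolds and the Existence of\\ Minimal Modular Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a pseudo-unitary braided fusion category has a minimal modular extension if and only if its Crane--Yetter invariant agrees with that of its M\"uger center on closed $4$-manifolds of signature zero. Finitely many manifolds, depending only on the center, suffice. We also compute the Witt group of every super-Tannakian category $\Rep(\tG,z)$. It follows that the complete obstruction to a minimal non-degenerate extension of an arbitrary braided fusion category with this center is a character of the torsion subgroup of a twisted spin bordism group, and that every character occurs.

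\medskip\noindent\emph{2020 Mathematics Subject Classification:} 18M20; 57R56; 57R90
\end{abstract}

\section{Introduction}

The aim of this paper is to decide which braided fusion categories have a minimal non-degenerate extension, by means of numbers that can be computed inside the category.

Let $\cB$ be a braided fusion category with M\"uger center $\cE=\cZ_2(\cB)$. A \emph{minimal non-degenerate extension}, or briefly a \emph{minimal extension}, is a non-degenerate braided fusion category $\cM\supset\cB$ in which the centralizer of $\cB$ is $\cE$. M\"uger conjectured that every unitary $\cB$ has one \cite{Mu}, and Drinfeld found a counterexample. Two problems remain:
\begin{enumerate}\itemsep=0pt
\item[(1)] Given $\cB$, decide whether it has a minimal extension.
\item[(2)] Given $\cE$, determine all obstructions that occur. Equivalently, compute the cokernel of the map $\cW\to\cW(\cE)$ from the Witt group to the Witt group over $\cE$ of \cite{DNO}.
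\end{enumerate}

Write $\cE=\Rep(\tG,z)$, where $z$ is central and $z^2=1$, and put $G=\tG/\langle z\rangle$. Galindo and Venegas-Ram\'irez \cite{GV} reduced the first problem to three steps. One must find a minimal extension $\cS$ of the de-equivariantization $\cB_G$, extend the action of $G$ to $\cS$, and check that a class $O_4\in H^4(G,\Cx)$ vanishes. Johnson-Freyd and Reutter \cite{JR} proved that the first step is always possible. The other two steps depend on the earlier choices, and they refer to structures that are not part of $\cB$.

Our answer involves two topological objects. The first is the bordism group $\Omega_4(\tG,z)$ of closed $4$-manifolds with structure group $(\mathrm{Spin}\times\tG)/\langle(-1,z)\rangle$. Its torsion subgroup $T(\tG,z)$ is finite, and is the kernel of the signature $\sigma$. The second is the Crane--Yetter invariant $\CY_\cB(X)$ of a closed connected oriented $4$-manifold \cite{CKY,BB}. It is a finite sum of link invariants of $\cB$, which we normalize as in \eqref{eq:CY}. For pseudo-unitary $\cB$, the explicit formula \eqref{eq:Z} refines it to a character $Z_\cB$ of $\Omega_4(\tG,z)$.

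Our main results are the following.

\begin{Theorem}[Theorem~\ref{thm:criterion}]\label{thm:A}
Let $\cB$ be a pseudo-unitary braided fusion category with M\"uger center $\cE=\Rep(\tG,z)$. The following are equivalent:
\begin{enumerate}\itemsep=0pt
\item[$(1)$] $\cB$ has a minimal non-degenerate extension $($which is then modular$)$.
\item[$(2)$] The character $Z_\cB$ is trivial on $T(\tG,z)$.
\item[$(3)$] $\CY_\cB(X)=\CY_\cE(X)$ for every closed connected oriented $4$-manifold $X$ with $\sigma(X)=0$.
\end{enumerate}
In $(3)$ it suffices to test a finite set of manifolds depending only on $\cE$. A number $\xi$ is the multiplicative central charge of a minimal extension of $\cB$ if and only if $Z_\cB=\xi^\sigma$.
\end{Theorem}

The next theorem needs neither pseudo-unitarity nor a spherical structure. Let $s\cW=\cW(\SV)$, and let $\cI$ be an Ising category of central charge $e^{2\pi i/16}$.

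\begin{Theorem}[Theorem~\ref{thm:witt} and Corollaries~\ref{cor:obstruction}, \ref{cor:split}]\label{thm:B}
Let $\cE=\Rep(\tG,z)$ with $z\neq1$. Let $A$ be the finite group of characters of $\Omega_4(\tG,z)$ that are trivial on the $K3$ surface.
\begin{enumerate}\itemsep=0pt
\item[$(1)$] There is an exact sequence $0\to A\to\cW(\cE)\to s\cW\to0$, and
\[
\cW(\cE)\cong(\cW\oplus A)\big/\big\langle\big([\cI],e^{-2\pi i\sigma/16}\big)\big\rangle .
\]
The sequence splits if and only if $\tG\cong G\times\langle z\rangle$ as a super-group.
\item[$(2)$] Every braided fusion category $\cB$ with M\"uger center $\cE$ has a canonical anomaly
\[
O(\cB)\in\Hom\big(T(\tG,z),\Cx\big),
\]
which is trivial if and only if $\cB$ has a minimal non-degenerate extension.
\item[$(3)$] Every character of $T(\tG,z)$ is the anomaly of a weakly integral category.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Theorem~\ref{thm:A} covers all unitary categories, which is the setting of M\"uger's conjecture, and there $O(\cB)$ is the restriction of $Z_\cB$. If $\cB$ is not pseudo-unitary, we do not obtain a link formula in $\cB$ itself. Its anomaly is then computed by the link formula in an auxiliary weakly integral category (Corollary~\ref{cor:obstruction}).
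\end{Remark}

For Tannakian $\cE$, Johnson-Freyd, Ostrik and Yu \cite{JOY} recently proved that $\cW(\Rep(G))\cong\cW\oplus H^4(G,\Cx)$. They proposed the kernel of $\cW(\cE)\to s\cW$ as the super analogue of $H^4$, and Theorem~\ref{thm:B} computes that kernel. A supercohomological description of the obstruction was sketched in \cite[Section~4]{JR}; as noted in \cite[Section~3]{JF}, the details have been lacking.

The invariant $Z_\cB$ comes from physics. Bulmash and Barkeshli \cite{BuB1} constructed a state sum for bosonic anomalies, and Tata, Kobayashi, Bulmash and Barkeshli \cite{TKBB} treated the fermionic case. Formulas based on handle decompositions, of which ours is a version, are in \cite{YZ,DYY}. The successive algebraic obstructions are studied in \cite{ABK,BuB2}, and are expected on physical grounds to match the bordism classification of anomalies. What we add is a proof that the numerical invariant is a complete obstruction, together with the resulting computation of Witt groups. Our construction of the invariant follows Walker's skein-theoretic method \cite{Wa}; see also \cite{CGHP}. The realization of anomalies adapts the symmetry extension method of \cite{WWW}, which is also used in \cite{JOY}.

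The proof of completeness does not compute the successive obstructions. Minimal extensions are sections of a fibration whose fiber has homotopy groups $\ZZ/2$, $\ZZ/2$ and $\Cx$. We map this fibration to the fibration of trivializations of $Z_\cB\,\xi^{-\sigma}$, and check that the map is an equivalence on one homotopy group at a time. The three checks use a Gauss sum, the sign $c_{f,f}=-1$, and a trace on the skein module of a solid torus. The cobordism hypothesis is not used.

The paper is organized as follows. Section~\ref{sec:prelim} recalls Witt groups, the lifting problem and twisted spin bordism. Section~\ref{sec:invariant} constructs $Z_\cB$. In Section~\ref{sec:obstruction} we prove Theorem~\ref{thm:A}. In Section~\ref{sec:witt} we prove Theorem~\ref{thm:B} and give examples.

\section{Preliminaries}\label{sec:prelim}

All categories are over $\CC$, and $\Cx$ has the discrete topology. Manifolds are smooth, compact and oriented. We refer to \cite{DGNO} for centralizers, (de-)equivariantization and braided $G$-crossed categories.

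\subsection{Braided fusion categories and their Witt groups}

If $\cB\subset\cM$ and $\cM$ is non-degenerate, then $\FPdim(\cB)\FPdim(C_\cM(\cB))=\FPdim(\cM)$, and likewise for global dimensions \cite[Theorems~3.10 and~3.14]{DGNO}. Hence a minimal extension of a pseudo-unitary category is pseudo-unitary. Weakly integral categories are pseudo-unitary \cite{ENO1}. A pseudo-unitary category always carries its unique spherical structure with positive dimensions $d_a$, which is preserved by all equivalences. We write $R_\cB=\sum_a d_a\,a$ for the regular element, the sum being over simple objects.

The \emph{central charge} of a non-degenerate pseudo-unitary category $\cS$ is
\[
\xi(\cS)=\dim(\cS)^{-1/2}\sum_a d_a^2\theta_a .
\]
It depends only on the Witt class of $\cS$ \cite{DMNO}.

Let $\cE$ be a symmetric fusion category. A fusion category $\cA$ is \emph{over} $\cE$ if it is given a braided functor $\cE\to\cZ(\cA)$ whose composite with $\cZ(\cA)\to\cA$ is fully faithful. The centralizer of $\cE$ in $\cZ(\cA)$ is denoted by $\cZ(\cA,\cE)$. The Witt group $\cW(\cE)$ consists of braided fusion categories with M\"uger center identified with $\cE$, under $\boxtimes_\cE$. Two of them have the same class if they become equivalent after multiplication by categories of the form $\cZ(\cA,\cE)$ \cite{DNO}. We have $-[\cB]=[\cB^\rev]$. Let
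\[
\iota\colon\ \cW=\cW(\Vc)\to\cW(\cE),\qquad [\cD]\mapsto[\cD\boxtimes\cE].
\]
The following lemma is essentially due to \cite{OY,JR}.

\begin{Lemma}\label{lem:witt}
We have $[\cB]=\iota[\cD]$ if and only if $\cB$ has a minimal extension that is Witt equivalent to $\cD$.
\end{Lemma}

\begin{proof}
Let $\cM$ be a minimal extension. Regard it as a category over $\cE$ through $\cE\subset\cM^\rev\subset\cZ(\cM)$. Then $\cZ(\cM,\cE)=\cM\boxtimes\cB^\rev$, so $[\cB]=\iota[\cM]$.

Conversely, suppose that $\cB\boxtimes_\cE\cQ\simeq\cD\boxtimes\cZ(\cA_2,\cE)$ with $\cQ=\cZ(\cA_1,\cE)$. Then $\cB$ and $\cQ$ centralize each other in $\cN=\cD\boxtimes\cZ(\cA_2)$, and $\FPdim(\cN)=\FPdim(\cB)\FPdim(\cQ)$. Consider the canonical connected \'etale algebra $\bigoplus_x x\boxtimes x^*$ of $\cQ\boxtimes\cQ^\rev\subset\cN\boxtimes\cZ(\cA_1)^\rev$. By \cite{DMNO}, its category of local modules is non-degenerate, is Witt equivalent to $\cD$, and has dimension $\FPdim(\cB)\FPdim(\cE)$. The free module functor embeds $\cB$ in it, because $\cB$ centralizes the algebra and the only summand of the algebra lying in $\cN\boxtimes\one$ is the unit.
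\end{proof}

\subsection{Minimal extensions as a lifting problem}

For a braided fusion category $\cC$, let $\sA(\cC)$ be the classifying space of its $2$-group of braided autoequivalences. Its homotopy groups are finite, and $\pi_2$ is the group of tensor automorphisms of the identity. A braided action of $G$ on $\cC$ is a map $BG\to\sA(\cC)$.

For non-degenerate $\cS$, let $\sP(\cS)$ be the classifying space of the $3$-group of invertible $\cS$-module categories. By \cite{ENO2} there is a principal fibration
\[
K(\Cx,3)\to\sP(\cS)\to\sA(\cS).
\]
Its class is the universal obstruction $O_4$. Maps $BG\to\sP(\cS)$ classify faithful braided $G$-crossed extensions of $\cS$ \cite[Theorem~7.12]{ENO2}. The group $\pi_2\sP(\cS)$ consists of the invertible objects, which act on the identity functor by double braiding. Composition with the Hopf map $\eta$ sends $x\in\pi_2$ to $c_{x,x}\in\pi_3=\Cx$.

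Now let $\cC$ be \emph{slightly degenerate}, that is, $\cZ_2(\cC)=\langle f\rangle\simeq\SV$. A minimal extension is $\ZZ/2$-graded, $\cS=\cC\oplus\cS_1$, and $f$ has double braiding $(-1)^{|a|}$ with an object $a$ of degree $|a|$. Let $\sA(\cS,f)$ and $\sP(\cS,f)$ be the covering spaces that correspond to the stabilizer of $f$. Restriction gives maps
\begin{equation}\label{eq:tower}
\sP(\cS,f)\to\sA(\cS,f)\to\sA(\cC).
\end{equation}

\begin{Proposition}[{\cite{DNO,LKW,JR}; see \cite[Section~3]{JF}}]\label{prop:16}
The map $\cW\to s\cW$ is surjective, and its kernel is cyclic of order $16$, generated by $[\cI]$. A slightly degenerate category $\cC$ has exactly sixteen minimal extensions, one in each Witt class above $[\cC]$. The $2$-groupoid of minimal extensions has $\pi_1\cong\pi_2\cong\ZZ/2$ at every base point.
\end{Proposition}

If $\cC$ is pseudo-unitary, the sixteen central charges thus form a coset of the group of sixteenth roots of unity. Since the sixteen Witt classes are distinct, the homotopy fiber $F$ of the composite \eqref{eq:tower} is connected. Its non-zero homotopy groups are
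\begin{equation}\label{eq:F}
\pi_1F\cong\ZZ/2,\qquad\pi_2F=\{\one,f\},\qquad\pi_3F=\Cx .
\end{equation}

We use the theorem of Galindo and Venegas-Ram\'irez in the following form. If $z=1$, take $\cS=\cC$ and omit $f$.

\begin{Proposition}[{\cite[Theorem~1.1 and its proof]{GV}}]\label{prop:GV}
Let $\cZ_2(\cB)=\Rep(\tG,z)$, let $\cC=\cB_G$, and let $\cS$ be a minimal extension of $\cC$. Then $\cB$ has a minimal extension $\cM$ with $(\cM_G)_e\simeq\cS$ if and only if the action $BG\to\sA(\cC)$ lifts to $\sP(\cS,f)$. In that case $\cM$ is Witt equivalent to $\cS$.
\end{Proposition}

Such lifting problems can always be solved after enlarging the group.

\begin{Lemma}\label{lem:kill}
Let $G$ be finite, and let $E\to BG$ be a fibration with connected fiber. Suppose that the fiber has finitely many non-zero homotopy groups, each finite abelian or equal to $\Cx$ with trivial action. Then there is a surjection of finite groups $G'\to G$ such that $BG'\to BG$ lifts to $E$.
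\end{Lemma}

\begin{proof}
The successive obstructions lie in group cohomology of degree at least two, and those with coefficients in $\Cx$ come from finite coefficients. A free profinite group mapping onto $G$ has cohomological dimension at most one. So each obstruction vanishes on some finite quotient of it that maps onto $G$. Repeat this finitely many times.
\end{proof}

\subsection{Super-groups and twisted spin bordism}

Put $K=K(\ZZ/2,2)=\sA(\SV)$, and let $\alpha$ denote its fundamental class as well as any pullback of it. For a space $Y$ over $K$, let $h_n(Y)$ be the bordism group of $n$-manifolds $X\to Y$ with a \emph{twisted spin structure}, that is, a homotopy between $w_2(X)$ and $\alpha$. This is the homology of a local system of spectra on $K$ with fiber $M\mathrm{Spin}$. In degrees $0,\dots,4$ the coefficients are $\ZZ$, $\ZZ/2$, $\ZZ/2$, $0$, $\ZZ$. The generators in positive degrees are the non-bounding circle, its square $T^2$, and the $K3$ surface, of signature $-16$.

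Let $I$ be the fiberwise Brown--Comenetz dual of this local system, with values in $\Cx$. For a pair of spaces over $K$, the sections of $\Sigma^nI$ satisfy
\begin{equation}\label{eq:BC}
\pi_0\Gamma(Y,Y_0;\Sigma^nI)=\Hom(h_n(Y,Y_0),\Cx).
\end{equation}

If $z\ne1$, the extension $\tG\to G$ makes $BG$ a space over $K$, and $\Omega_4(\tG,z)=h_4(BG)$. If $\cZ_2(\cB)=\Rep(\tG,z)$, this map to $K$ is the composite $BG\to\sA(\cB_G)\to\sA(\SV)$. In the language of \cite{GV}, the action is fermionic. If $z=1$, then $\Omega_4(\tG,z)=\Omega_4^{\mathrm{SO}}(BG)=\ZZ\oplus H_4(G)$.

In both cases the group is finitely generated and $\sigma$ is a rational isomorphism, so $T(\tG,z)=\ker\sigma$. A \emph{based structure} on a connected manifold is a homomorphism $s$ from the fundamental group of its oriented frame bundle to $\tG$ that sends the rotation loop to $z$. Every bordism class is represented by a connected manifold with a based structure.

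\section{Four-manifold invariants of categorical actions}\label{sec:invariant}

In this section $\cC$ is pseudo-unitary, and either non-degenerate or slightly degenerate. Put
\[
\epsilon=\dim\cZ_2(\cC)\in\{1,2\},\qquad D=\dim(\cC)/\epsilon,\qquad\omega=R_\cC/\epsilon .
\]
We use two standard properties of $\omega$; see \cite{Mu,BB}. Any strand may be slid over a circle colored by $\omega$. A zero-framed meridian colored by $\omega$ acts on a strand as $D$ times the projection onto its transparent part.

\subsection{Skein modules with local coefficients}

A \emph{$\cC$-manifold} is a manifold with a map to $\sA(\cC)$ and, if $\epsilon=2$, a twisted spin structure. The map classifies a locally constant stack of ribbon categories with fiber $\cC$. For a $\cC$-manifold $M$ of dimension three, let $\Sk(M)$ be the vector space spanned by ribbon graphs whose edges and coupons are colored by sections of this stack. The relations are the usual skein relations in balls, where the stack is trivial.

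Let $\epsilon=2$, and let $\gamma\subset M$ be a framed knot. Choose along $\gamma$ a section $f$ together with an isomorphism $f\otimes f\cong\one$, and let $f_\gamma$ be the resulting colored knot. The choice trivializes $\alpha$ along $\gamma$, so the circle $\gamma$ inherits a spin structure. Put $[\gamma]=f_\gamma$ if this spin structure bounds, and $[\gamma]=-f_\gamma$ otherwise. Changing the section, or changing the framing by one twist, reverses both the sign and $f_\gamma$. Hence $[\gamma]$ depends on neither.

Adding $[\gamma]$ to a graph is a well-defined operator on $\Sk(M)$, since $f$ is transparent. It is the identity for a small unknot, and its square is the identity. These operators respect band sums, because $f$ is invertible of dimension one and a spin surface has an even number of non-bounding boundary circles. They therefore define an action of $H_1(M;\ZZ/2)$.

\begin{Definition}
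For a closed connected $\cC$-manifold $M$ of dimension three, let $V_\cC(M)=V(M)$ be $\Sk(M)$ if $\epsilon=1$, and the space of coinvariants of $H_1(M;\ZZ/2)$ in $\Sk(M)$ if $\epsilon=2$.
\end{Definition}

For the boundary of a ball, $V(S^3)=\CC$, with the empty graph $\varnothing$ as basis.

\begin{Lemma}\label{lem:sphere}
Let $M$ be obtained from $M'$ by attaching a $3$-handle along a non-separating sphere $S$, in the category of $\cC$-manifolds. Then graphs in $M'\setminus S$ define an isomorphism $i\colon V(M)\to V(M')$.
\end{Lemma}

\begin{proof}
Removing balls does not change a skein module, so $i$ is defined. Fuse the strands of a graph that cross $S$ into a sum of simple strands $x$. A small $\omega$-circle has value $D$, and can be moved across $S$ to become a meridian of $x$. Hence the terms with $x$ not transparent vanish.

Keeping the terms with $x=\one$ defines a \emph{cutting map} $\Sk(M')\to\Sk(M)$. It inserts dual bases of the skein modules of the two new balls, so it respects isotopies and skein relations, and it is left inverse to $i$. This proves the lemma if $\epsilon=1$. If $\epsilon=2$, we get $\Sk(M')=i\Sk(M)\oplus[\gamma_0]\,i\Sk(M)$, where $\gamma_0$ crosses $S$ once. Now take coinvariants.
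\end{proof}

\subsection{The bordism character}

Let $W$ be a $\cC$-cobordism from $M$ to $M'$, both connected, that consists of a single $k$-handle. The stack is trivial on the handle. Define $V(W)\colon V(M')\to V(M)$, on graphs $\Gamma$ in the common part of $M$ and $M'$, by
\begin{equation}\label{eq:handles}
\Gamma\mapsto D^{1/2}\,\Gamma\quad(k=1),\qquad
\Gamma\mapsto D^{-1/2}\,\Gamma\cup\omega\quad(k=2),\qquad
\Gamma\mapsto D^{-1/2}\,\Gamma\quad(k=3).
\end{equation}
For $k=2$, the color $\omega$ is placed on the attaching circle, using the framing and the trivialization given by the handle. These maps are well defined by Lemma~\ref{lem:sphere} and the sliding property.

\begin{Proposition}\label{prop:functor}
The maps \eqref{eq:handles} extend to a contravariant functor on connected $\cC$-cobordisms between non-empty connected $3$-manifolds. Every map $V(W)$ is invertible.
\end{Proposition}

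\begin{proof}
Any two decompositions of $W$ into handles of index $1$, $2$, $3$ with connected levels are related by isotopies, interchanges of disjoint handles, and births and deaths of cancelling pairs \cite[Theorem~1.7 and its proof]{Ju}. These moves take place inside $W$, so they carry the $\cC$-structure along.

Isotopy invariance is clear. For two disjoint handles, the graphs that avoid both span the source by Lemma~\ref{lem:sphere}, and the two composites agree on them. For a cancelling pair of indices $1$ and $2$, the attaching circle $\gamma$ crosses the belt sphere once. Only the transparent part of $\omega$ survives. It is $\one$ or $(1+[\gamma])/2$, and acts as the identity; the scalar factors cancel. For a pair of indices $2$ and $3$, the attaching circle bounds a disc over which its framing and color extend. It contributes $D$, which cancels the factor $D^{-1}$.

Handles of index $1$ and $3$ give isomorphisms by Lemma~\ref{lem:sphere}. The double of a $2$-handle cobordism adds $D^{-1}$ times an $\omega$-circle with a zero-framed $\omega$-meridian. This again leaves only the transparent part of $\omega$, so it is the identity. The same holds for the double in the opposite order.
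\end{proof}

Let $X$ be a connected $\cC$-manifold of dimension four with connected boundary $M$. Removing a ball gives a linear form $\phi_X\colon V(M)\to\CC$, which is an isomorphism. Likewise a connected $N$ with $\partial N=-M$ gives a vector $v_N\in V(M)$. For closed connected $X$, removing two balls gives a number $Z_\cC(X)\in\Cx$. We have $Z_\cC(X\cup_MN)=\phi_X(v_N)$. Extend $Z_\cC$ multiplicatively to disconnected manifolds.

Explicitly, let a closed $X$ have $h_k$ handles of index $k$, with $h_0=h_4=1$. Let $X_{(k)}$ be the union of the handles of index at most $k$, and let $L\subset\partial X_{(1)}$ be the attaching link of the $2$-handles. By Lemma~\ref{lem:sphere}, every graph $\Gamma\subset\partial X_{(1)}$ is a multiple $\langle\Gamma\rangle\varnothing$ of the empty graph in $V(\partial X_{(1)})$. Then
\begin{equation}\label{eq:Z}
Z_\cC(X)=D^{(h_1-h_2-h_3)/2}\,\langle L(\omega)\rangle .
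\end{equation}

\begin{Proposition}\label{prop:bordism}
The number $Z_\cC(X)$ depends only on the bordism class of the $\cC$-manifold $X$. It is multiplicative under $\boxtimes$ of non-degenerate categories, and under $\boxtimes_{\SV}$ of slightly degenerate categories.
\end{Proposition}

\begin{proof}
We check invariance under the attachment of a $5$-dimensional handle. By \eqref{eq:Z}, the invariant is $1$ on $S^4$ and on $S^1\times S^3$. By functoriality, it is multiplicative under connected sum. This deals with indices $0$, $1$, $4$ and $5$. Handles of index $2$ and $3$ exchange $S^1\times D^3$ and $D^2\times S^2$, with structures restricted from $D^2\times D^3$. The space $V(S^1\times S^2)$ is spanned by $\varnothing$, and both linear forms take the value $D^{1/2}$ on it.

In a product, the two factors centralize each other, and both $D$ and $\omega$ are products. Superposition of graphs therefore shows that \eqref{eq:Z} is multiplicative.
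\end{proof}

\begin{Definition}
Let $\cB$ be pseudo-unitary with $\cZ_2(\cB)=\Rep(\tG,z)$. The character $Z_\cB$ of $\Omega_4(\tG,z)$ is the pullback of $Z_{\cB_G}$ along the action $BG\to\sA(\cB_G)$.
\end{Definition}

\subsection{Relation with the Crane--Yetter invariant}

For a $\cB$-colored graph $\Gamma\subset\partial X_{(1)}$, let $\langle\Gamma\rangle_\cB$ be the number obtained by applying the cutting map of $\cB$ at every $1$-handle and evaluating in $S^3$. With $D=\dim(\cB)/|\tG|$, put
\begin{equation}\label{eq:CY}
\CY_\cB(X)=|\tG|^{h_1-h_2}\,D^{(h_1-h_2-h_3)/2}\,\langle L(R_\cB)\rangle_\cB .
\end{equation}
By \cite{BB}, this is the Crane--Yetter state sum, up to a positive factor that depends only on $\dim(\cB)$, $|\tG|$ and the Euler characteristic.

\begin{Proposition}\label{prop:sum}
We have $\CY_\cB(X)=\sum_sZ_\cB(X,s)$, where $s$ runs over the based structures on $X$. In particular, $\CY_\cE(X)$ is the number of based structures.
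\end{Proposition}

\begin{proof}
Put $\cC=\cB_G$. Each of the $|\tG|^{h_1}$ based structures $s$ on $X_{(1)}$ makes it a $\cC$-manifold. Objects of $\cB=\cC^G$ are global sections of the stack, so a $\cB$-colored graph has a value $\langle\Gamma\rangle_s$. We claim that
\[
\langle\Gamma\rangle_\cB=|\tG|^{-h_1}\sum_s\langle\Gamma\rangle_s .
\]
If $z\ne1$, multiplying the holonomy of a $1$-handle by $z$ changes the sign of the terms in which $f$ crosses its belt sphere. These terms cancel in the sum. The other terms are given by inserting $\sum_kg(e_k)\otimes e^k$, where $g\in G$ is the holonomy, $(e_k)$ is a basis of $\Hom_\cC(\one,x)$, and $x\in\cB$ is the product of the strands through the handle. Averaging over $g$ projects onto $\Hom_\cC(\one,x)^G=\Hom_\cB(\one,x)$. This proves the claim.

Each component of $L$ has a holonomy $r\in\tG$, normalized so that $s$ extends over its handle exactly when $r=1$. An object of $\cE$ placed on this component acts on $V(\partial X_{(1)})$ by its character at $r$. Since $R_\cB=R_\cB R_\cE/|\tG|$, only the structures that extend over all $2$-handles contribute. These are the based structures on $X$. For them $R_\cB$ becomes $|G|R_\cC=|\tG|\omega$, and the formula follows from \eqref{eq:Z}. Finally, $Z_\cE=1$ by \eqref{eq:Z}.
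\end{proof}

\section{Obstruction theory for minimal non-degenerate extensions}\label{sec:obstruction}

All categories in this section are pseudo-unitary. We first identify $Z$ with the $H^4$-obstruction in the non-degenerate case, and then use this to treat the slightly degenerate case.

\subsection{The $H^4$-obstruction}

Let $\cS$ be non-degenerate. By the relative Hurewicz theorem, $H_4(\sA(\cS),\sP(\cS))\cong\Cx$. We write $o$ for this isomorphism, and also for its composite with the map from $H_4(\sA(\cS))$, which is the pairing with $O_4$. There is a universal choice between $o$ and $o^{-1}$, which we fix in the next proof.

\begin{Theorem}\label{thm:bosonic}
For every closed $4$-manifold $X\to\sA(\cS)$ we have $Z_\cS(X)=\xi(\cS)^{\sigma(X)}\,o([X])$.
\end{Theorem}

\begin{proof}
\emph{Step 1: the formula holds if $X$ lifts to $\sP(\cS)$.} By the Kan--Thurston theorem \cite{KT}, there is a discrete group $\pi$ with a homology equivalence $B\pi\to\sP(\cS)$. By bordism invariance, we may assume that $X$ maps to $B\pi$.

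The construction of \cite[Theorem~7.12]{ENO2} gives a braided $\pi$-crossed category $\cL=\bigoplus_g\cL_g$ with $\cL_e=\cS$. We claim that it is a modular $\pi$-category in the sense of \cite{TV}, with positive dimensions and with $\dim\cL_g=D$. For a finite group this is known, since $\cL$ is then the de-equivariantization of a pseudo-unitary modular category \cite{Ki}. In general, each axiom involves finitely many degrees, so it can be checked after pullback to a finitely generated free group $\Phi$. By Lemma~\ref{lem:kill}, there is a finite group $G'$ with a map $BG'\to\sP(\cS)$ that is onto on $\pi_1$. The map from $B\Phi$ factors through it, which reduces us to the finite case. The pivotal structures so obtained agree, because on a simple object they are determined by having equal and positive left and right traces. This proves the claim.

By \cite{TV}, a closed connected $3$-manifold $M\to B\pi$ with surgery link $\ell$ has an invariant
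\[
\tau(M)=\xi(\cS)^{-\sigma(\ell)}D^{-(|\ell|+1)/2}\,\mathrm{ev}(\ell).
\]
Here a component whose meridian has holonomy $g$ is colored by the regular element of $\cL_g$. Take $M=\partial X_{(2)}$ and $\ell=U\cup L$, where $U$ is the zero-framed unlink that represents the $1$-handles. Then $\sigma(\ell)=\sigma(X)$, and $L$ is colored by $R_\cS=\omega$. By the sliding property, $\Gamma\mapsto\mathrm{ev}(U\cup\Gamma)$ is a linear form on $V(\partial X_{(1)})=\CC\varnothing$. Its value on $\varnothing$ is $D^{h_1}$. Hence
\[
\tau(M)=\xi(\cS)^{-\sigma(X)}D^{(h_1-h_2-1)/2}\langle L(\omega)\rangle .
\]
But $M$ is also surgery on a zero-framed unlink with $h_3$ components, which gives $\tau(M)=D^{(h_3-1)/2}$. By \eqref{eq:Z}, $Z_\cS(X)=\xi(\cS)^{\sigma(X)}$.

Since $\Omega_4^{\mathrm{SO}}(\sA(\cS))=\ZZ\oplus H_4(\sA(\cS))$, it follows that $\zeta=Z_\cS\,\xi(\cS)^{-\sigma}$ is a character of the finite group $H_4(\sA(\cS))$. It is trivial on the image of $H_4(\sP(\cS))$, which is $\ker o$.

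\emph{Step 2: a pointed example.} Let $\cD$ be pointed and non-degenerate, with quadratic form $q$ and bicharacter $b$. An invertible object $p$ gives a map $S^2\to\sA(\cD)$, which extends to $\CC\mathrm P^2$. Let $y\in H_4(\sA(\cD))$ be the resulting class. The trivializations of the stack on the $0$-handle and the $2$-handle differ along the attaching circle by $b(p,-)^{\pm1}$. Thus
\[
Z_\cD(\CC\mathrm P^2)=\dim(\cD)^{-1/2}\sum_aq(a)\,b(p,a)^{\pm1}=\xi(\cD)\,q(p)^{-1}.
\]
The top cell is attached by $\eta$, so $o(y)=q(p)^{\pm1}$ with a universal sign. We fix the convention so that $o(y)=q(p)^{-1}=\zeta(y)$.

\emph{Step 3.} Let $x\in H_4(\sA(\cS))$. Since $o(x)$ is a root of unity, we can choose $\cD=\cZ(\Vc_{\ZZ/n})$ and $p$ with $o(x)o(y)=1$. Push $x$ and $y$ forward to $\sA(\cS\boxtimes\cD)$. This preserves $o$, since the corresponding maps of Picard spaces are the identity on $\pi_3$. It preserves $\zeta$, by Proposition~\ref{prop:bordism} and Step~1. Now $x+y\in\ker o$, so $\zeta(x)\zeta(y)=1$. Therefore $\zeta(x)=o(x)$.
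\end{proof}

\subsection{Comparison with a minimal extension}

Let $\cC$ be slightly degenerate and let $\cS$ be a minimal extension. We keep the notation $D=\dim(\cC)/2$, so that $\dim(\cS)=4D$. A manifold over $\sA(\cS,f)$ with a twisted spin structure is both a $\cC$-manifold and an $\cS$-manifold. In dimension three, define
\[
j\colon\ V_\cC(M)\to V_\cS(M),\qquad
\Gamma\mapsto\frac1{|H_1(M;\ZZ/2)|}\sum_{\gamma\in H_1(M;\ZZ/2)}[\gamma]\,\Gamma .
\]

\begin{Lemma}\label{lem:j}
The maps $j$ commute with cobordism maps. In particular, $Z_\cC=Z_\cS$ on $h_4(\sA(\cS,f))$.
\end{Lemma}

\begin{proof}
In the situation of Lemma~\ref{lem:sphere}, half of the classes $\gamma$ cross the sphere. Their terms vanish in $V_\cS$, since $f$ is not transparent in $\cS$. Thus $ji=\frac12ij$. The factor $\frac12$ is the ratio of $(4D)^{-1/2}$ to $D^{-1/2}$, which settles the handles of index $1$ and $3$.

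For a $2$-handle, let $M^\circ$ be the complement of the attaching solid torus. The group $H_1(M^\circ;\ZZ/2)$ maps onto the first homology of both ends, so both averages may be taken over it. It contains the meridian of the attaching circle. Averaging over the meridian kills the odd part of $R_\cS$ and leaves $R_\cC=2\omega$. The claim follows from $2(4D)^{-1/2}=D^{-1/2}$. Finally, $j$ is the identity for $S^3$.
\end{proof}

Let $\Upsilon$ be the simple current autoequivalence of $\cS$ given by $\Upsilon(a)=a\otimes f^{|a|}$; compare \cite{ABK,BuB2}. Its tensor structure braids $f^{|a|}$ past the second object and then uses $f\otimes f\cong\one$. It is braided: on two odd objects, the sign from the double braiding with $f$ cancels the sign $c_{f,f}=-1$. It restricts to the identity on $\cC$, so it defines a loop in the fiber $F$.

Give $T^3=S^1_t\times S^1_x\times S^1_y$ the spin structure that bounds on $S^1_t$ and does not bound on $S^1_x$ or $S^1_y$. Map $T^3$ to $F$ by the loop $\Upsilon$ on $S^1_t$. There are two fillings,
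\[
X_1=D^2\times S^1_x\times S^1_y,\qquad X_2=S^1_t\times S^1_x\times D^2 .
\]
The first is a $\cC$-manifold with constant stack. The second is an $\cS$-manifold that lifts to $\sP(\cS,f)$.

\begin{Lemma}\label{lem:torus}
We have $\phi_{X_2}\circ j=\lambda\,\phi_{X_1}$ on $V_\cC(T^3)$, for a real number $\lambda\le0$.
\end{Lemma}

\begin{proof}
The space $V_\cC(T^3)$ is one-dimensional, so it suffices to show that $\phi_{X_1}(\varnothing)>0$ and $\phi_{X_2}(j\varnothing)\le0$. Both fillings have two $1$-handles, and one $2$-handle attached along the commutator curve.

For simple $a\in\cC$ we have $\theta_{f\otimes a}=-\theta_a$, so $f$ does not occur in $a\otimes a^*$. The commutator curve colored by $a$ therefore has value $d_a^{-2}d_a$. Hence $\phi_{X_1}(\varnothing)=D^{1/2}\operatorname{rank}(\cC)/2>0$.

For $w\in\{\one,f\}$, the $\cS$-skein module of the solid torus $S^1_x\times D^2$ with one boundary point colored by $w$ is
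\[
H_w=\bigoplus_a\Hom_\cS(a,a\otimes w).
\]
Consider a $w$-colored circle in the direction $t$, together with a graph $\Gamma$ in a fiber $S^1_x\times S^1_y$. The value of $\phi_{X_2}$ on it is $(4D)^{1/2}\tr(\Upsilon\Gamma\mid H_w)$. Indeed, cutting the $t$-handle breaks the commutator curve colored by $a$ into a basis vector of $\Hom(a,a\otimes w)$ and its dual, one of which is transported by $\Upsilon$. Cutting the $x$-handle then gives the corresponding diagonal matrix coefficient, times a factor $d_a^{-1}$ that cancels the weight of $a$ in $R_\cS$.

With product framings, $j\varnothing=\frac18(1+f_t)(1-f_x)(1-f_y)$. Therefore
\[
\phi_{X_2}(j\varnothing)=D^{1/2}\tr(\Upsilon Q\mid H_\one\oplus H_f),\qquad Q=\tfrac14(1-f_x)(1-f_y).
\]
The operator $Q$ is idempotent, so it is enough to show that $\Upsilon=-1$ on its image.

On $H_\one$ we have $f_y[a]=(-1)^{|a|}[a]$ and $f_x[a]=[a\otimes f]$. The image of $Q$ is spanned by the vectors $[a]-[a\otimes f]$ with $a$ odd, and $\Upsilon$ negates them.

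On $H_f$, let $\psi\colon a\to a\otimes f$ be an isomorphism, so that $a$ is odd. The tensor structure of $\Upsilon$ on the pair $(a,f)$ is $\mathrm{id}_a\otimes c_{f,f}=-1$. Hence $\Upsilon$ sends $\psi$ to $-\psi\otimes\mathrm{id}_f\in\Hom(a\otimes f,(a\otimes f)\otimes f)$. Transporting this back along $\psi\colon a\cong a\otimes f$ gives
\[
(\psi^{-1}\otimes\mathrm{id}_f)\circ(-\psi\otimes\mathrm{id}_f)\circ\psi=-\psi .
\]
So $\Upsilon=-1$ on all of $H_f$.
\end{proof}

\subsection{The lifting theorem}

We can now prove the central result of the paper.

\begin{Theorem}\label{thm:lift}
Let $\cS$ be a minimal extension of a slightly degenerate pseudo-unitary category $\cC$, and let $Y$ be a CW complex. A map $Y\to\sA(\cC)$ lifts to $\sP(\cS,f)$ if and only if $Z_\cC=\xi(\cS)^\sigma$ on $h_4(Y)$.
\end{Theorem}

\begin{proof}
Abbreviate \eqref{eq:tower} to $\sP\to\sA'\to\sA$, and treat the maps as inclusions when forming relative groups. Put $\chi=Z_\cC\,\xi(\cS)^{-\sigma}$, a character of $h_4(\sA)$.

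\emph{Step 1: extension of $\chi$ to a relative character.} There is an exact Mayer--Vietoris sequence
\[
h_4(\sA')\to h_4(\sA)\oplus h_4(\sA',\sP)\to h_4(\sA,\sP)\xrightarrow{\ \partial\ }h_3(\sA').
\]
The fundamental class and $o$ give a character of $h_4(\sA',\sP)$. By Lemma~\ref{lem:j} and Theorem~\ref{thm:bosonic}, it agrees with $\chi$ on $h_4(\sA')$. So the two characters together define a character $u$ of $\ker\partial$.

Let $e\in h_4(\sA,\sP)$ be the class of $(X_1,T^3)$. It is the product of $\Upsilon\in\pi_1F=\pi_2(\sA,\sP)$ with the spin manifold $T^2$, so $2e=0$. We claim that $u$ extends to a character of $h_4(\sA,\sP)$ with $u(e)=-1$. Since $\Cx$ is divisible, this is clear if $\partial e\ne0$.

If $\partial e=0$, choose a connected twisted spin manifold $N\to\sA'$ with $\partial N=-T^3$. In $h_4(\sA,\sP)$ we have $e=[X_1\cup N]-[N,\partial N]$. Since $X_2$ lifts to $\sP$, we have $[N,\partial N]=[X_2\cup N]$ in $H_4(\sA',\sP)$. The two closed manifolds have the same signature, by Novikov additivity. By Theorem~\ref{thm:bosonic} and Lemma~\ref{lem:j},
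\[
u(e)^{-1}=\frac{o([X_2\cup N])}{\chi(X_1\cup N)}
=\frac{Z_\cS(X_2\cup N)}{Z_\cC(X_1\cup N)}
=\frac{\phi_{X_2}(jv_N)}{\phi_{X_1}(v_N)}=\lambda .
\]
Now $u(e)^2=1$, and $\lambda\le0$ by Lemma~\ref{lem:torus}. Thus $u(e)=-1$, and any extension of $u$ will do.

\emph{Step 2: comparison of fibrations.} By \eqref{eq:BC}, $u$ is represented by a section of $\Omega^\infty\Sigma^4I$ over $\sA$, in the class $\chi$, together with a null-homotopy over $\sP$. Let $E\to\sA$ be the fibration of fiberwise paths from the zero section to this section. A map $Y\to\sA$ lifts to $E$ exactly when $\chi$ is trivial on $h_4(Y)$. The null-homotopy is a map $\sP\to E$ over $\sA$. It remains to prove that the induced map of fibers $F\to F'$ is a weak equivalence.

We have $\pi_kF'=\Hom(\Omega_{3-k}^{\mathrm{Spin}},\Cx)$. Thus $F'$ is connected and has the same homotopy groups as in \eqref{eq:F}. Up to sign, the map on $\pi_k$ sends $a\in\pi_kF=\pi_{k+1}(\sA,\sP)$ to the character $N\mapsto u(a\times N)$.

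On $\pi_3$ this map is $o$, which is an isomorphism. On $\pi_2$, the composite of the generator $f$ with $\eta$ is $c_{f,f}=-1\in\pi_3F$. This has non-trivial image in $\pi_3F'$, so $f$ has non-trivial image in $\pi_2F'$. On $\pi_1$, the image of $\Upsilon$ is non-trivial because $u(e)=-1$. In degrees $1$ and $2$ all the groups have order two, so the map is an isomorphism in every degree.
\end{proof}

\subsection{The existence criterion}

\begin{Theorem}\label{thm:criterion}
Let $\cB$ be pseudo-unitary with M\"uger center $\cE=\Rep(\tG,z)$. Then $\cB$ has a minimal extension of central charge $\xi$ if and only if $Z_\cB=\xi^\sigma$. Conditions $(1)$--$(3)$ of Theorem~{\rm\ref{thm:A}} are equivalent. If the classes $[X_k,s_k]$, with $X_k$ connected, generate $T(\tG,z)$, then it suffices to test $(3)$ on the manifolds $X_k$.
\end{Theorem}

\begin{proof}
Put $\cC=\cB_G$, and let $\cS$ be a minimal extension of $\cC$. We claim that $\cB$ has a minimal extension $\cM$ with $(\cM_G)_e\simeq\cS$ if and only if $Z_\cB=\xi(\cS)^\sigma$. For $z\ne1$, this is Proposition~\ref{prop:GV} together with Theorem~\ref{thm:lift}. For $z=1$, it follows from Proposition~\ref{prop:GV} and Theorem~\ref{thm:bosonic}, because $H^4(G,\Cx)=\Hom(H_4(G),\Cx)$ and every class in $H_4(G)$ is represented by a manifold. In both cases $\xi(\cM)=\xi(\cS)$.

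Suppose that $Z_\cB=\xi^\sigma$ for some $\xi\in\Cx$. If $z=1$, evaluation on $\CC\mathrm P^2$ gives $\xi=\xi(\cC)$. If $z\ne1$, evaluation on $K3$ gives $\xi^{16}=\xi(\cS)^{16}$, by Lemma~\ref{lem:j} and Theorem~\ref{thm:bosonic}. By Proposition~\ref{prop:16} we can then choose $\cS$ with $\xi(\cS)=\xi$. This proves the first assertion. A character has the form $\xi^\sigma$ exactly when it is trivial on $\ker\sigma=T(\tG,z)$, so (1) and (2) are equivalent.

If $\sigma(X)=0$, each $Z_\cB(X,s)$ is a root of unity. By Proposition~\ref{prop:sum}, $\CY_\cB(X)$ is the sum of these numbers and $\CY_\cE(X)$ counts them. The two are equal exactly when $Z_\cB(X,s)=1$ for every $s$. The remaining assertions follow.
\end{proof}

\section{Witt groups of super-Tannakian categories}\label{sec:witt}

In this section $z\ne1$. For a connected space $Y$ over $K$, let $A(Y)$ be the group of characters of $h_4(Y)$ that are trivial on $K3$. Put $A=A(BG)$, a finite group. We first show that every element of $A$ is of the form $Z_\cB$.

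\subsection{Twisted supercohomology}

Let $I_{\Cx}$ be the Brown--Comenetz dual of the sphere, and put $J=\tau_{\ge2}\Sigma^4I_{\Cx}$. Its homotopy groups are $\ZZ/2$, $\ZZ/2$, $\Cx$ in degrees $2$, $3$, $4$. We meet two local systems on $K$ with fiber $J$.

The first is $\tau_{\ge2}\Sigma^4I$. Since $\Omega_3^{\mathrm{Spin}}=0$, the long exact sequence of the truncation and \eqref{eq:BC} give
\[
\pi_0\Gamma(Y;\tau_{\ge2}\Sigma^4I)=A(Y).
\]

For the second, regard $K$ as the groupoid of symmetric categories $\cV$ equivalent to $\SV$. Let $P$ be the Picard spectrum of invertible $\cV$-module categories. Its homotopy groups are $\ZZ/2$, $\ZZ/2$, $\Cx$. The first two are generated by the modules over the Clifford algebra $\mathrm{Cl}_1$ and by the odd line. Multiplication by $\eta$ is injective on both, because the flip of $\mathrm{Cl}_1\otimes\mathrm{Cl}_1$ is implemented by an odd element and $c_{f,f}=-1$. The canonical map $P\to\Sigma^2I_{\Cx}$ is an isomorphism on $\pi_2$, hence also on $\pi_1$ and $\pi_0$. This well-known argument gives $\Sigma^2P\simeq J$. The group
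\[
\SH(Y)=\pi_0\Gamma(Y;\Sigma^2P)
\]
is twisted supercohomology in degree four; see \cite{De}. To compare the two twistings we use the following lemma.

\begin{Lemma}\label{lem:unique}
Up to equivalence, at most one local system on $K$ with fiber $J$ has a section whose image in $H^2(K;\pi_2J)$ is $\alpha$. In its Atiyah--Hirzebruch spectral sequence, $d_2$ is induced by $\Sq^2+\alpha$.
\end{Lemma}

\begin{proof}
For $k\ge1$ we have $\pi_k\Aut(J)=\Hom(\pi_{4-k}J,\Cx)$. This is $\ZZ/2$ for $k=1,2$, generated by $\eta$ and $\eta^2$, and it is zero otherwise. So a local system has a primary invariant $w\in H^2(K;\ZZ/2)$. Two local systems with the same $w$ differ by a class $\kappa\in H^3(K;\ZZ/2)=\{0,\Sq^1\alpha\}$.

The differential $d_2$ is $\Sq^2+w$, followed by $\ZZ/2\subset\Cx$ where appropriate. Since $\alpha$ survives, $\alpha^2+w\alpha=0$, and so $w=\alpha$.

Twisting by $\kappa$ changes the gluing over the $3$-cells by $\eta^2$. It therefore changes $d_3(\alpha)$ by the image of $\kappa\alpha$ in
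\[
H^5(K;\Cx)/d_2H^3(K;\ZZ/2).
\]
The group $H^5(K;\ZZ/2)$ has basis $\Sq^2\Sq^1\alpha$, $\alpha\Sq^1\alpha$. The operation $\Sq^1$ sends both classes to $(\Sq^1\alpha)^2\ne0$. Hence both map to the generator of $H^5(K;\Cx)\cong\ZZ/2$. It follows that $d_2(\Sq^1\alpha)=0$, and that twisting by $\kappa=\Sq^1\alpha$ changes $d_3(\alpha)$. So $\alpha$ cannot survive both before and after the twisting.
\end{proof}

\subsection{Realization of anomalies}

Fix $\cV\simeq\SV$. Let $\mathsf{Mor}$ be the $3$-groupoid of weakly integral fusion categories over $\cV$ and invertible bimodule categories over $\cV$. It is symmetric monoidal under $\boxtimes_\cV$, and the component of its unit is $BP$. For a coherent model, let $\mathbb V$ be the presentably symmetric monoidal $(2,1)$-category of small finitely cocomplete $\cV$-module categories. Then $\cA\mapsto\Mod_\cA(\mathbb V)$ identifies $\mathsf{Mor}$ with a symmetric monoidal subgroupoid of the $\infty$-category of presentable $\mathbb V$-modules \cite[Sections~4.8.4 and~4.8.5]{Lu}.

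Let $\mathsf{Br}$ be the $2$-groupoid of braided categories over $\cV$ that are equivalent to $\cZ(\cA,\cV)$ for some $\cA\in\mathsf{Mor}$. The category $\cZ(\cA,\cV)$ consists of the endomorphisms of the identity of $\Mod_\cA(\mathbb V)$. This gives a lax symmetric monoidal map $\mathsf{Mor}\to\mathsf{Br}$. It is symmetric monoidal: a braided functor out of a slightly degenerate category is fully faithful, and the dimensions agree.

These constructions are natural in $\cV$, so they give fibrations over $K$. A section $m$ of $\mathsf{Br}$ over a connected space $Y$ is a map $Y\to\sA(\cC)$ over $K$, for some $\cC\in\mathsf{Br}$. The minimal extension $\cS=\cZ(\cA)$ of $\cC$ has central charge $1$. So the pullback $Z(m)$ of $Z_\cC$ lies in $A(Y)$.

\begin{Lemma}\label{lem:principal}
The map $\mathsf{Mor}\to\mathsf{Br}$ is a principal $BP$-bundle. The resulting class $c(m)\in\SH(Y)$ is additive under $\boxtimes_\cV$, and $c(m)=0$ if and only if $Z(m)=1$.
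\end{Lemma}

\begin{proof}
An invertible bimodule over $\cV$ is an invertible bimodule together with an identification of the two copies of $\cV$ under the induced equivalence of centers. Morita classes are determined by centers, and invertible $\cA$-bimodules form the Picard $3$-group of $\cS=\cZ(\cA)$ \cite{ENO2,Gr}. Moreover, $\cS$ is the only Witt trivial minimal extension of $\cC$. So, as $\cV$ varies, the part of $\mathsf{Mor}\to\mathsf{Br}$ above the component of $\cC$ is $\sP(\cS,f)\to\sA(\cC)$. Its fiber is $F$.

The unit component of $\mathsf{Br}$ is contractible. Hence our map factors through $\mathsf{Mor}/BP\to\mathsf{Br}$, which has fiber $F/BP$. The orbit map $BP\to F$ is an isomorphism on $\pi_3=\Cx$ and on $\pi_2=\{\one,f\}$. Thus $\pi_3(F/BP)=0$. If the orbit map were zero on $\pi_1$, the generator of $\pi_2(B^2P)$ would lift to $F/BP$. Its composite with $\eta$ would then vanish, which is false. So the orbit map is an equivalence, and $\mathsf{Mor}/BP\simeq\mathsf{Br}$.

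The classifying map $\mathsf{Mor}/BP\to B^2P$ is symmetric monoidal, which gives additivity. Finally, $c(m)=0$ means that $m$ lifts to $\sP(\cS,f)$. By Theorem~\ref{thm:lift}, this is equivalent to $Z(m)=1$.
\end{proof}

\begin{Lemma}\label{lem:compare}
The local systems $\Sigma^2P$ and $\tau_{\ge2}\Sigma^4I$ are equivalent. The edge homomorphism $\mu\colon A(Y)\to H^2(Y;\ZZ/2)$ sends $e^{2\pi i\sigma/16}$ to $\alpha$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:unique}, it suffices to find in each system a section over $K$ that is non-zero on the bottom cell $S^2$.

For $\Sigma^2P$, take $c(m)$, where $m$ is the section $\cV\mapsto\cI\boxtimes\cV$. Here $\cS=\cI\boxtimes\cI^\rev$. The class of $S^2$ in $\pi_2\sA(\cC)$ acts on $f$ by $-1$, whereas every invertible object of $\cS$ centralizes $f$. So $S^2$ does not lift to $\sP(\cS,f)$, and $c(m)$ is non-zero on it.

For the other system, take $e^{2\pi i\sigma/16}\in A(K)$. For the same reason, $S^2\to\sA(\SV)$ does not lift to $\sP(\cI,f)$. Since $Z_{\SV}=1$, Theorem~\ref{thm:lift} shows that $e^{2\pi i\sigma/16}$ is non-trivial on $h_4(S^2)$. The last assertion follows by naturality.
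\end{proof}

\begin{Theorem}\label{thm:realize}
Every element of $A$ is $Z_\cB$ for some weakly integral braided fusion category $\cB$ with $\cZ_2(\cB)=\Rep(\tG,z)$ and $[\cB_G]=0$ in $s\cW$.
\end{Theorem}

\begin{proof}
We first show that every class in $\SH(BG)$ is of the form $c(m)$. Let $E\to BG$ be the corresponding fiberwise principal $BP$-bundle. By Lemma~\ref{lem:kill}, there are a surjection of finite groups $G'\to G$, with kernel $H$, and a map $t\colon BG'\to E$ over $BG$. For $y\in BG$, let $Y_y\simeq BH$ be the fiber of $BG'\to BG$.

Each $e\in E_y$ gives a map $e-t\colon Y_y\to BP$, that is, a diagram of invertible $\mathbb V$-modules. After choosing a point of $Y_y$, this diagram is a monoidal functor $H\to P$. The functor defines an $H$-graded extension $\cA_e$ of $\cV$, which is a fusion category over $\cV$ of dimension $2|H|$ \cite{ENO2}. The colimit of the diagram is $\Mod_{\cA_e}(\mathbb V)$; this is the description of modules over a Thom object in \cite[Section~7]{CCRY}. Loops in $E$ act by bimodules that are sums of invertible $\cV$-modules over a coset of $H$, so they are finite and semisimple.

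The colimit is independent of choices and natural in $e$ and $y$. It commutes with tensoring by invertible $\mathbb V$-modules. We therefore obtain a $BP$-equivariant map $E\to\mathsf{Mor}$ over $K$. Passing to quotients gives a section $m$ of $\mathsf{Br}$ over $BG$ with $c(m)=[E]$.

Next suppose that $Z(m)=Z(m')$. Choose $n$ with $c(n)=-c(m)$. By Lemma~\ref{lem:principal} and Proposition~\ref{prop:bordism}, we get $Z(m'\boxtimes_\cV n)=Z(m\boxtimes_\cV n)=1$, and hence $c(m')=c(m)$. So $Z$ takes at least $|\SH(BG)|$ values in $A$. By Lemma~\ref{lem:compare}, $|\SH(BG)|=|A|$, so every element of $A$ is a value $Z(m)$. The section $m$ is a fermionic action of $(\tG,z)$ on some $\cC\in\mathsf{Br}$, and $\cB=\cC^G$ has the required properties.
\end{proof}

\subsection{The Witt group and the complete obstruction}

Let $\cE=\Rep(\tG,z)$, and let $\cW_0$ be the kernel of the homomorphism $\cW(\cE)\to s\cW$, $[\cB]\mapsto[\cB_G]$. To pass from arbitrary categories to pseudo-unitary ones, we use a construction of Johnson-Freyd.

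\begin{Lemma}[{\cite[Section~3]{JF}}]\label{lem:complement}
Let $\cB$ be any braided fusion category with M\"uger center $\cE$, and let $\cS$ be a minimal extension of $\cB_G$. There is a weakly integral $\cQ$ with M\"uger center $\cE$ such that $[\cB]+[\cQ]=\iota[\cS]$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:kill} and Proposition~\ref{prop:GV}, there is a surjection $G'\to G$ such that $(\cB_G)^{G'}$ has a minimal extension $\cM$ Witt equivalent to $\cS$. It contains $\cB=(\cB_G)^G$. The centralizer $\cQ=C_\cM(\cB)$ has M\"uger center $\cE$ and integer dimension $2|G'|^2/|G|$. Comparing dimensions shows that $\cB$ and $\cQ$ generate $\cB\boxtimes_\cE\cQ\simeq C_\cM(\cE)$. Now apply Lemma~\ref{lem:witt}.
\end{proof}

\begin{Theorem}\label{thm:witt}
The assignment $\cB\mapsto Z_\cB$ induces an isomorphism $\cW_0\cong A$, and
\[
\cW(\cE)\cong(\cW\oplus A)\big/\big\langle\big([\cI],e^{-2\pi i\sigma/16}\big)\big\rangle .
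\]
\end{Theorem}

\begin{proof}
Let $\cB$ be pseudo-unitary with $[\cB]=0$. By Lemma~\ref{lem:witt}, it has a Witt trivial minimal extension. This has central charge $1$, so $Z_\cB=1$ by Theorem~\ref{thm:criterion}. Together with multiplicativity, this shows that $Z$ is a well-defined homomorphism on the subgroup of classes that have a pseudo-unitary representative.

If $[\cB]\in\cW_0$, then $\cB_G$ has a Witt trivial minimal extension $\cS$, by Proposition~\ref{prop:16}. Lemma~\ref{lem:complement} gives $[\cB]=[\cQ^\rev]$, so we may take $\cB$ to be pseudo-unitary. Then $Z_\cB(K3)=\xi(\cS)^{-16}=1$. Thus $Z$ maps $\cW_0$ to $A$, and it is onto by Theorem~\ref{thm:realize}. If $Z_\cB=1$, then Theorem~\ref{thm:lift} and Proposition~\ref{prop:GV} give a minimal extension of $\cB$ that is Witt equivalent to $\cS$. So $[\cB]=0$ by Lemma~\ref{lem:witt}. Hence $\cW_0\cong A$.

By Proposition~\ref{prop:16}, we have $\iota(\cW)+\cW_0=\cW(\cE)$ and $\iota^{-1}(\cW_0)=\langle[\cI]\rangle$. The category $\cI\boxtimes\cE$ has the minimal extension $\cI\boxtimes\cZ(\cE)$, so its character is $e^{2\pi i\sigma/16}$. The presentation follows.
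\end{proof}

\begin{Corollary}\label{cor:obstruction}
There is an exact sequence
\[
\cW\xrightarrow{\ \iota\ }\cW(\cE)\xrightarrow{\ O\ }\Hom\big(T(\tG,z),\Cx\big)\to0 .
\]
A category $\cB$ has a minimal extension if and only if $O(\cB)=1$. For pseudo-unitary $\cB$, the anomaly $O(\cB)$ is the restriction of $Z_\cB$. In general it is the restriction of $Z_\cQ^{-1}$, for any $\cQ$ as in Lemma~{\rm\ref{lem:complement}}. Every anomaly is attained by a weakly integral category.
\end{Corollary}

\begin{proof}
The subgroup generated by $K3$ meets $T(\tG,z)$ trivially, so the restriction map from $A$ to $\Hom(T(\tG,z),\Cx)$ is onto. Its kernel consists of the characters $\xi^\sigma$ with $\xi^{16}=1$. Theorem~\ref{thm:witt} now gives the exact sequence, and Lemma~\ref{lem:witt} gives the criterion. For pseudo-unitary $\cB$, the class $[\cB]-\iota[\cS]\in\cW_0$ has character $Z_\cB\,\xi(\cS)^{-\sigma}$, which agrees with $Z_\cB$ on $T(\tG,z)$. The last two assertions follow from Lemma~\ref{lem:complement} and Theorem~\ref{thm:realize}.
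\end{proof}

In particular, every braided fusion category with M\"uger center $\cE$ has a minimal extension if and only if $\Omega_4(\tG,z)$ is torsion-free. The least $n\ge1$ such that $\cB^{\boxtimes_\cE n}$ has a minimal extension for all $\cB$ is the exponent of $T(\tG,z)$.

Unlike in the Tannakian case, the kernel $\cW_0$ need not be a direct summand.

\begin{Corollary}\label{cor:split}
The surjection $\cW(\cE)\to s\cW$ splits if and only if $\tG\cong G\times\langle z\rangle$ as a super-group.
\end{Corollary}

\begin{proof}
For such a super-group, $\cC\mapsto\cC\boxtimes\Rep(G)$ is a splitting. Conversely, let $r\colon\cW(\cE)\to A$ be a retraction. By Lemma~\ref{lem:compare}, the homomorphism $\mu r\iota\colon\cW\to H^2(G;\ZZ/2)$ sends $[\cI]$ to $\alpha$. The relation $2[\cC(\mathfrak{sl}_2,6)]=3[\cC(\mathfrak{sl}_2,2)]$ of \cite[Section~6]{DMNO} shows that a generator of $\langle[\cI]\rangle$, and hence $[\cI]$, lies in $2\cW$. Therefore $\alpha=0$.
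\end{proof}

\subsection{Examples}

By Lemmas~\ref{lem:unique} and~\ref{lem:compare}, the group $A$ is filtered by subquotients of $H^2(G;\ZZ/2)$, $H^3(G;\ZZ/2)$ and $H^4(G,\Cx)$, with $d_2=\Sq^2+\alpha$. We give one example where all obstructions vanish, and one where the obstruction is not a class in $H^4(G,\Cx)$.

\begin{Proposition}
If $G$ is cyclic, every braided fusion category with M\"uger center $\Rep(\tG,z)$ has a minimal non-degenerate extension.
\end{Proposition}

\begin{proof}
We have $H^4(G,\Cx)=0$, so $A=0$ if $|G|$ is odd. Otherwise, let $x$ and $y$ generate $H^1(G;\ZZ/2)$ and $H^2(G;\ZZ/2)$. If $\alpha=0$, then $d_2y=y^2\ne0$. Also $d_2(xy)=(-1)^{xy^2}$, which is non-trivial on a $5$-dimensional lens space. So $A=0$. If $\alpha=y$, then $xy=d_2x$, so $\mu$ is injective and $A$ is generated by $e^{2\pi i\sigma/16}$. In each case $\iota$ is onto by Theorem~\ref{thm:witt}.
\end{proof}

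\begin{Example}
Let $G=(\ZZ/4)^3$ and $\tG=G\times\langle z\rangle$. The standard generators $x_k$ of $H^1(G;\ZZ/2)$ have square zero, so $\Sq^2(x_1x_2x_3)=0$. Hence $x_1x_2x_3$ is represented by a character in $A$. This character takes the value $-1$ on $X=T^3\times S^1$, where $T^3\to BG$ is the standard map and the last circle is non-bounding. By Theorem~\ref{thm:realize}, it is $Z_\cB$ for a weakly integral $\cB$, which therefore has no minimal extension.

The manifold $X$ has signature zero and maps to zero in the fourth homology of any space through which its map to $BG$ is continued. If the action of $G$ extended to a minimal extension $\cS$ of $\cB_G$, then Lemma~\ref{lem:j} and Theorem~\ref{thm:bosonic} would give $Z_\cB(X)=1$. So the action extends to none of the sixteen minimal extensions, and the second step of the criterion of \cite{GV} fails for every choice in the first.
\end{Example}

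\end{document}
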